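\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\mathem{\textbf}
\newcommand\N{{\mathbb N}}
\newcommand\Z{{\mathbb Z}}
\newcommand\tree{{\mathcal T}}
\newcommand\Aut{\mathsf{Aut}}
\newcommand\Sym{\mathsf{Sym}}
\newcommand\Mach{\mathsf{Mach}}
\newcommand\st[2]{\langle #1,\ #2\rangle}

\begin{document}
\title[Burnside and Milnor Problems for Cellular Automata]
  {On the Burnside and Milnor Problems\\ for Reversible Cellular Automata}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cellular Automata, Spinal Groups, Periodic Groups,
  Intermediate Growth, Brin--Thompson Groups}
\subjclass[2020]{37B15, 20E08, 20F50, 20F69}

\begin{abstract}
  We show that the automorphism group of the full two-sided shift
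  contains infinite finitely generated periodic groups and groups of
  intermediate growth, and that the Brin--Thompson group $2V$ does too.
  In fact both groups contain the first Grigorchuk group, all spinal
  groups defined by periodic sequences, and all finitely generated
  groups of bounded tree automorphisms.
\end{abstract}

\maketitle

\renewcommand\thepart{\Roman{part}}

%----------------------------------------------------------------
\section{Introduction}
The reversible cellular automata on a finite alphabet $\Lambda$ form a
group $\Aut(\Lambda^\Z)$, the automorphism group of the full shift. Its
subgroups have been studied since the work of Gustav
Hedlund~\cite{hedlund}. The group is residually finite, and it contains
all finite groups and free groups~\cite{blr}, and all right-angled Artin
groups~\cite{kim-roush}. Its class of subgroups is closed under direct
and free products~\cite{salo:note}, it fails the Tits
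alternative~\cite{salo:tits}, and it has distorted
elements~\cite{callard-salo}. Two classical questions have, to our
knowledge, remained open for it:
\begin{itemize}
\item (Burnside's problem) Can finitely many reversible cellular
  automata generate an infinite group whose elements all have finite
  order?
\item (Milnor's problem) Can they generate a group of intermediate
  growth?
\end{itemize}
The same questions arise for Matthew Brin's group $2V$~\cite{brin}. For
Thompson's group $V$ itself, Claas R\"over showed that periodic subgroups
are locally finite~\cite{rover}.

We answer both questions affirmatively, for both groups. The examples
are the \mathem{spinal groups} of Laurent Bartholdi and Zoran
\v{S}uni\'k~\cite{bs}, which include the periodic groups of Rostislav
Grigorchuk~\cite{gri:burnside,gri:degree}. These groups act on words, but
not locally, since a generator may have to read arbitrarily far before it
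acts. Nicol\'as Matte Bon~\cite{mattebon} realized the Grigorchuk groups
by local rules on certain minimal subshifts, inside their topological
full groups. The difficulty with a full shift is that the rules must
satisfy all the relations on \emph{every} configuration.

The proof rests on two tools:
\begin{itemize}
\item The ``spine''. In the form given to them in~\cite{bs}, the
  generators act only next to one ray $qqq\dots$ of the tree. So a
  generator changes a word only at its start, or just after its initial
  run of $q$'s, and it does not need to know the length of that run.
\item A ``two-stack code''. We cut a word into pieces, starting from its
  far end, and deal the pieces alternately onto two stacks. The two
  places where a generator acts are then both at the tops of the stacks
  (Lemma~\ref{spine}). Any pair of stacks with a correct top is the code
  of some word, lying over inert remainders (Lemma~\ref{decode}), so no
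  configuration can violate a relation.
\end{itemize}

Several ingredients are borrowed. Simulating a Turing machine by a
cellular automaton, with a private zone for each head, is a standard
device; see~\cite{kari-ollinger,callard-salo}. Groups of Turing machines
were studied in~\cite{bks}, and their relation with $2V$
in~\cite{belk-bleak}. Counters can be run in real time on a single
tape~\cite{seiferas-vitanyi}. Our code was suggested by the SMART machine
of Julien Cassaigne, Nicolas Ollinger and Rodrigo
Torres-Avil\'es~\cite{smart}, which counts by moving a run of blanks from
one side of its head to the other. That machine also underlies the
distorted element of Antonin Callard and Ville Salo~\cite{callard-salo}.
The passage from spinal groups to all bounded automorphisms is a theorem
of Bartholdi, Vadim Kaimanovich and Volodymyr Nekrashevych~\cite{bkn}.

The first part of the paper sets up the groups and the code. The second
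proves the following results:
\begin{itemize}
\item Every finitely generated group of bounded tree automorphisms
  embeds in $\Aut(\{0,1\}^\Z)$ and in $2V$ (see Theorem~\ref{main}).
\item Over a suitable alphabet, an element of length $n$ becomes a
  cellular automaton of radius $O(\log n)$ (see Theorem~\ref{radius}).
\item Both groups contain, for every prime $p$, an infinite finitely
  generated $p$-group of intermediate growth. They also contain groups
  of non-uniform exponential growth (see Corollary~\ref{examples}).
\end{itemize}

%****************************************************************
\part{Spinal Groups and Machines}
\section{Cellular Automata, the Group $2V$ and Machines}
A \mathem{cellular automaton} of radius $\rho$ is a map
$F:\Lambda^\Z\to\Lambda^\Z$ that commutes with the shift and for which
$F(c)_0$ depends only on $c_{-\rho},\dots,c_\rho$. The invertible ones
form the group $\Aut(\Lambda^\Z)$.

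Let $C=\{0,1\}^\N$. The group $2V$ consists of the bijections of
$C\times C$ for which there is a finite partition of $C\times C$ into
rectangles $uC\times vC$, on each of which the map has the form
$(uL,vR)\mapsto(u'L,v'R)$. Here $u,v,u',v'$ are finite words.

\subsection{Local maps}
Fix a finite alphabet $\Sigma$ with at least two symbols. A
\mathem{state} is a triple $(\varepsilon,L,R)$, where
$\varepsilon\in\{+,-\}$ is a sign and $L,R$ are finite words over
$\Sigma$, the left and right \mathem{stacks}. Its \mathem{size} is
$|L|+|R|$. Its \mathem{$r$-top} is the state $(\varepsilon,u,v)$, where
$u$ and $v$ are the prefixes of $L$ and $R$ of lengths $\min(r,|L|)$ and
$\min(r,|R|)$.

A map $f$ from states to states is \mathem{local of radius $r$} if
\[ f(\varepsilon,uL',vR')=(\varepsilon',u'L',v'R') \]
whenever $(\varepsilon,u,v)$ is the $r$-top of the argument, where
$(\varepsilon',u',v')=f(\varepsilon,u,v)$. Such a map is also local of
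every larger radius.

\begin{lemma}\label{compose}
  Let $f$ be local of radius $r$. For each $r$-top $\tau$, let $f_\tau$
  be local of radius $r'$. Then the map $s\mapsto f_{\tau(s)}(f(s))$,
  where $\tau(s)$ is the $r$-top of $s$, is local of radius $r+r'$.
\end{lemma}
\begin{proof}
  The $(r+r')$-top of $s$ determines $\tau(s)$. For each stack, it shows
  either the whole stack or $r'$ symbols below those that $f$ replaces.
  It therefore determines the $r'$-top of $f(s)$, and neither step
  touches a symbol outside it.
\end{proof}

A \mathem{machine} is a size-preserving permutation of the set of states
that is local and has a local inverse. By Lemma~\ref{compose}, the
machines form a group, which we denote by $\Mach(\Sigma)$.

\subsection{Two ways to run a machine}
\begin{proposition}\label{toCA}
  The group $\Mach(\Sigma)$ embeds in $\Aut(\Lambda^\Z)$, where
  $|\Lambda|=2|\Sigma|+2$. A machine of radius $r$ is sent to a cellular
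  automaton of radius $2r$.
\end{proposition}
\begin{proof}
  Let $\Lambda$ consist of two \mathem{heads} $h_+,h_-$ and two disjoint
  copies $\Sigma_L,\Sigma_R$ of $\Sigma$. In a configuration, the
  \mathem{zone} of a head consists of its own cell, the maximal run of
  $\Sigma_L$-cells immediately to its left, and the maximal run of
  $\Sigma_R$-cells immediately to its right. These runs may be empty or
  infinite. Different zones are disjoint. Read outwards from the head, a
  zone spells a sign and two stacks, so it has an $r$-top.

  Let $f$ be a machine of radius $r$. Define $F$ by replacing, in every
  zone, the $|u|+|v|+1$ cells that spell the $r$-top $(\varepsilon,u,v)$
  by cells that spell $f(\varepsilon,u,v)$. Since $f$ preserves size,
  the same number of cells is needed. All other cells are left alone. A
  cell can change only if it is within distance $r$ of the head of its
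  zone, and its new value is determined by the cells within distance $r$
  of that head. Thus $F$ is a cellular automaton of radius $2r$.

  Each zone occupies the same interval after $F$ is applied. Indeed, the
  interval still consists of $\Sigma_L$-cells, one head and
  $\Sigma_R$-cells, in this order. The cell just to its left, if there
  is one, was not in $\Sigma_L$. That cell either lies in no zone and is
  unchanged, or is the last cell of another zone, which is never in
  $\Sigma_L$. The right end is symmetric.

  In a periodic configuration all zones are finite, and $F$ acts on each
  of them as $f$. Periodic configurations are dense and cellular
  automata are continuous. Hence $F$ does not depend on the choice of
  $r$, and $f\mapsto F$ is a homomorphism. It is injective, because
  every state is spelled by a zone of some periodic configuration.
\end{proof}

\begin{proposition}\label{to2V}
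  There is a homomorphism $\Mach(\Sigma)\to2V$ such that each machine in
  its kernel fixes all states whose two stacks are both long enough.
\end{proposition}
\begin{proof}
  The rule of a machine $f$ of radius $r$ also applies to infinite
  stacks. It defines a map $f_\infty$ of
  $\{+,-\}\times\Sigma^\N\times\Sigma^\N$ by finitely many prefix
  replacements. If finite states $s_n$ agree with $s$ on longer and
  longer tops, then so do $f(s_n)$ and $f_\infty(s)$. Hence $f_\infty$
  does not depend on $r$, and $f\mapsto f_\infty$ is a homomorphism.

  Encode $\Sigma$ by a complete binary prefix code, and write the sign
  as one extra bit in front of the left stack. This identifies
  $\{+,-\}\times\Sigma^\N\times\Sigma^\N$ with $C\times C$, and turns
  $f_\infty$ into an element of $2V$.

  If $uL=u'L$ for all $L\in\Sigma^\N$, then $u=u'$. So if $f_\infty$ is
  the identity, then $f$ fixes every state whose stacks both have length
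  at least $r$.
\end{proof}

%----------------------------------------------------------------
\section{The Groups}
Let $q\ge2$ and $Y=\{1,\dots,q\}$, and let $\tree$ be the rooted tree of
finite words over $Y$. The \mathem{section} $g_u$ of $g\in\Aut(\tree)$ at
a word $u$ is defined by $g(uw)=g(u)g_u(w)$. A permutation of $Y$ acts on
$\tree$ by changing only the first letter, and we call such automorphisms
\mathem{rooted}. We write $q^n$ for the word made of $n$ letters $q$.

\subsection{Spinal groups}
Let $G_A\le\Sym(Y)$ be transitive and let $G_B$ be a finite group. Let
$\omega=\omega_1\omega_2\dots$ be a sequence of epimorphisms
$G_B\to G_A$, such that each non-trivial element of $G_B$ lies in
infinitely many of the kernels and outside infinitely many of them. Let
$b\in G_B$ act on $\tree$ by
\[ b(q^n1zw)=q^n\,1\,\omega_{n+1}(b)(z)\,w\qquad(n\ge0,\ z\in Y), \]
fixing all words that are not of this form. The \mathem{spinal group}
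$G_\omega$ is generated by these automorphisms and by $G_A$, acting by
rooted automorphisms. The \mathem{Grigorchuk $2$-groups} are the case
$q=2$, $G_B=(\Z/2\Z)^2$. The \mathem{first Grigorchuk group} is the one
for which $\omega$ runs cyclically through the three epimorphisms.

\begin{theorem}[\cite{bs}]\label{bs}
  Every spinal group has subexponential growth, and growth at least
  $\exp(c\sqrt n)$ for some $c>0$. If $G_A$ acts regularly on $Y$, then
  the order of every element of $G_\omega$ divides a power of $q$.
\end{theorem}

\subsection{The mother group}
Let $A=\Sym(Y)$ be the group of all rooted automorphisms. Let $B$ be the
finite group of all automorphisms $b$ of the form
\begin{equation}\label{directed}
  b(q^n)=q^n,\qquad b(q^ny)=q^n\sigma(y),\qquad
  b(q^nyzw)=q^n\,\sigma(y)\,\alpha_y(z)\,w,
\end{equation}
for $n\ge0$, $y\in Y\setminus\{q\}$ and $z\in Y$. Here $\sigma$ is a
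permutation of $Y$ fixing $q$, and the $\alpha_y$ are arbitrary
permutations of $Y$. The \mathem{mother group} of~\cite{bkn} is
$M_q=\langle A,B\rangle$. We write $M_q^+$ for the group of all
automorphisms whose sections at the letters of $Y$ lie in $M_q$. It
contains $M_q$ and is isomorphic to $M_q\wr\Sym(Y)$.

\begin{lemma}\label{periodic}
  If $\omega$ is periodic of period $r$, then $G_\omega$ embeds in
  $M_{q^r}$.
\end{lemma}
\begin{proof}
  Take the words of length $r$ as a new alphabet, with the word $q^r$ in
  the role of the letter $q$. The group $G_\omega$ acts faithfully on the
  new tree, and rooted automorphisms stay rooted. By periodicity,
  $b\in G_B$ fixes $q^r$ and has section $b$ there. Its section at
  $q^{r-1}1$ is the rooted automorphism $\omega_r(b)$, and its sections
  at the other words of length $r$ are trivial. So $b$ has the
  form~\eqref{directed}.
\end{proof}

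Following Said Sidki~\cite{sidki}, call $g\in\Aut(\tree)$
\mathem{bounded} if it has finitely many distinct sections, and the
number of words $u$ of length $n$ with $g_u\ne1$ is bounded independently
of $n$. The groups $G_\omega$ with $\omega$ periodic consist of bounded
automorphisms. So do the Gupta--Sidki groups, the Basilica group and the
iterated monodromy groups of post-critically finite polynomials;
see~\cite{bkn}.

\begin{theorem}[{\cite[Theorem~3.3]{bkn}}]\label{bkn}
  Every finitely generated group of bounded automorphisms of a regular
  rooted tree embeds in $M_q\wr\Sym(Y)$ for some $q$.
\end{theorem}

For spinal groups, and hence for the two problems of the introduction,
Lemma~\ref{periodic} can be used in place of this theorem.

%----------------------------------------------------------------
\section{The Two-Stack Code}
\subsection{Factorization of words}
A \mathem{stub} is a word $q^nz$ and a \mathem{block} is a word $yq^nz$,
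where $n\ge0$, $y\ne q$, and $z$ is any letter. The value $z=q$ is
allowed.

\begin{lemma}\label{factor}
  Every non-empty word $x$ over $Y$ factors uniquely as
  $x=F_0F_1\dots F_m$ with $m\ge0$, where $F_0$ is a stub or a block and
  $F_1,\dots,F_m$ are blocks.
\end{lemma}
\begin{proof}
  If all letters of $x$ other than the last are equal to $q$, then $x$
  is a stub and no suffix of $x$ is a block. Otherwise $x$ is not a stub
  and exactly one suffix of $x$ is a block. It starts at the last
  non-final letter different from $q$, and it must be the last factor.
  Remove it, and continue by induction if anything is left.
\end{proof}

\subsection{Words as states}
From now on $\Sigma$ is the following alphabet of $2q$ symbols:
\[ \Sigma=\{0\}\cup\{\dot y\mid y\in Y\setminus\{q\}\}
   \cup\{\bar z\mid z\in Y\}. \]
The \mathem{code} of a stub or a block is the word of the same length
given by
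\[ \kappa(q^nz)=\bar z\,0^n,\qquad \kappa(yq^nz)=\dot y\,\bar z\,0^n. \]
Thus the last letter is moved in front of the run.

The sign of a state will tell which stack is \mathem{active}. We write
\[ \st UV_+=(+,U,V),\qquad \st UV_-=(-,V,U), \]
so that the active stack always comes first. The state $\st UV_\varepsilon$
is \mathem{admissible} if $U$ begins with some $\bar z$ or some
$\dot y\bar z$, and $V$ does not begin with $0$.

A \mathem{base} is a triple $\beta=(\delta,P,Q)$, made of a sign and two
possibly empty words over $\Sigma$, such that neither $P$ nor $Q$ begins
with $0$, and $Q$ does not begin with any $\dot y\bar z$. For a base
$\beta$ and a non-empty word $x=F_0\dots F_m$, factored as in
Lemma~\ref{factor}, put
\[ [x,\beta]=\begin{cases}
  \st{\kappa(F_0)\kappa(F_2)\cdots\kappa(F_m)P}
     {\kappa(F_1)\kappa(F_3)\cdots\kappa(F_{m-1})Q}_{\delta}
     & m\text{ even},\\[2pt]
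  \st{\kappa(F_0)\kappa(F_2)\cdots\kappa(F_{m-1})Q}
     {\kappa(F_1)\kappa(F_3)\cdots\kappa(F_m)P}_{-\delta}
     & m\text{ odd}.
\end{cases} \]
In other words, the factors are dealt alternately onto the two stacks,
beginning with $F_m$, which goes on $P$. The stack that receives $F_0$ is
active. The size of $[x,\beta]$ is $|x|+|P|+|Q|$.

\begin{lemma}[Decoding]\label{decode}
  The map $(x,\beta)\mapsto[x,\beta]$ is a bijection onto the set of
  admissible states.
\end{lemma}
\begin{proof}
  Every state $[x,\beta]$ is admissible. Given an admissible state
  $\st UV_\varepsilon$, remove from $U$ its prefix $\bar z0^n$ or
  $\dot y\bar z0^n$, with $n$ maximal. This is the code of a stub or
  block $F_0$. Then turn to the two stacks alternately, starting with
  $V$, and remove each time a prefix $\dot y\bar z0^n$ with $n$ maximal.
  Stop as soon as the stack whose turn it is has no such prefix. This
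  yields blocks $F_1,\dots,F_m$. Let $Q$ be what remains of the stack at
  which we stopped, let $P$ be what remains of the other, and put
  $\delta=(-1)^m\varepsilon$.

  Neither $P$ nor $Q$ begins with $0$. This follows from the maximality
  of the runs removed, except for $Q$ when $m=0$, where it follows from
  admissibility. So $\beta=(\delta,P,Q)$ is a base, and by
  Lemma~\ref{factor} the given state is $[F_0\dots F_m,\beta]$.

  Conversely, applied to $[x,\beta]$ the procedure returns $x$ and
  $\beta$. Each run of zeros is read with its correct length, because
  what lies below it does not begin with $0$. The procedure stops on
  reaching $Q$, by the definition of a base.
\end{proof}

For $g\in\Aut(\tree)$, define a permutation $\widehat g$ of the set of
states by
\begin{equation}\label{action}
  \widehat g\,[x,\beta]=[g(x),\beta],
\end{equation}
and let $\widehat g$ fix the states that are not admissible. By
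Lemma~\ref{decode}, the map $g\mapsto\widehat g$ is a well-defined
injective homomorphism. Each $\widehat g$ preserves size, since $g$
preserves length. It remains to find automorphisms $g$ for which
$\widehat g$ is local.

\subsection{Access to the first letter}
\begin{lemma}\label{first}
  Let $g\in\Aut(\tree)$ and $t\in Y$, and suppose that $\widehat{g_t}$ is
  local of radius $r$. Then on the states $[x,\beta]$ for which $x$
  begins with $t$, the map $\widehat g$ agrees with a local map of radius
  $r+4$. If the hypothesis holds for all $t\in Y$, then $\widehat g$ is
  local of radius $r+4$.
\end{lemma}
\begin{proof}
  Write a letter $t$ in front of a non-empty word $x=F_0\dots F_m$. If
  $F_0$ is a stub, then $tF_0$ is a stub when $t=q$ and a block when
  $t\ne q$. If $F_0$ is a block, then $t$ is a new factor, namely a stub.
  So $[tx,\beta]$ is obtained from $[x,\beta]$ by the following rule,
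  which we call \mathem{pushing} $t$:
  \begin{align*}
    \st{\bar zU}{V}_\varepsilon&\mapsto\st{\bar z0U}{V}_\varepsilon
      &&\text{if }t=q,\\
    \st{\bar zU}{V}_\varepsilon&\mapsto\st{\dot t\bar zU}{V}_\varepsilon
      &&\text{if }t\ne q,\\
    \st{\dot y\bar zU}{V}_\varepsilon&\mapsto
      \st{\bar tV}{\dot y\bar zU}_{-\varepsilon}&&\text{for all }t.
  \end{align*}
  In the last line the stacks stay on their sides, and only the active
  one changes.

  In the other direction, the $2$-top of a state shows whether it is
  admissible. If it is, the $2$-top also shows the first letter of its
  word. That letter is $y$ if the active stack begins with $\dot y$, it
  is $q$ if the active stack begins with $\bar z0$, and it is $z$ if the
  active stack begins with $\bar z$ not followed by $0$. The word has
  length $1$ exactly when the third case occurs and the other stack does
  not begin with the code of a block. If the word is longer, its first
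  letter can be removed by reversing the corresponding line above. We
  call this \mathem{popping}. Pushing and popping are local of radius
  $2$, if we let them fix the states to which they do not apply.

  Now $\widehat g$ is computed as follows. If the state is not
  admissible, do nothing. If its word is a single letter $t$, replace
  the top symbol $\bar t$ of the active stack by $\overline{g(t)}$.
  Otherwise pop the first letter $t$, apply $\widehat{g_t}$, and push
  $g(t)$. Both claims follow from Lemma~\ref{compose}.
\end{proof}

In particular, $\widehat a$ is local of radius $4$ for every $a\in A$.

\subsection{Access to the end of the run}
\begin{lemma}[Spine]\label{spine}
  For every $b\in B$, the map $\widehat b$ is local of radius $8$.
\end{lemma}
\begin{proof}
  Let $b$ be given by~\eqref{directed}, and consider a state
  $[x,\beta]$. Its $2$-top shows the first letter of $x$. If that letter
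  is $y\ne q$, then the section $b_y=\alpha_y$ is rooted, and
  Lemma~\ref{first} gives a rule of radius $8$.

  Suppose that $x=F_0\dots F_m$ begins with $q$. Then $F_0=q^nz$ is a
  stub, and either $z=q$ or $n\ge1$. The $2$-top shows whether $m=0$. If
  $m=0$, then $b(x)=q^n\sigma(z)$, and we replace $\bar z$ by
  $\overline{\sigma(z)}$.

  If $m\ge1$, write $F_1=yq^kw$ with $w\in Y$. The state is
  \[ \st{\bar z\,0^nU}{\dot y\,\bar w\,0^kV}_\varepsilon, \]
  where $U$ and $V$ hold the later factors and the base. The first
  letter of $x$ different from $q$ is $z$ if $z\ne q$, and $y$ if $z=q$.
  Call this letter $e$, and put $e'=\sigma(e)$, so that $e'\ne q$. The
  letter after $e$ lies in $F_1$. Let $t$ be its image under $\alpha_e$.
  Then $b(x)=F_0'F_1'F_2\dots F_m$, where $F_0'$ and $F_1'$ are as
  follows.
  \[ \renewcommand\arraystretch{1.35}
  \begin{array}{|l|c|c|c|l|}\hline
    \text{Case} & t & F_0' & F_1' & \text{New state}\\ \hline
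    z\ne q,\ t\ne q & \alpha_z(y) & q^ne' & t\,q^kw &
      \st{\overline{e'}\,0^nU}{\dot t\,\bar w\,0^kV}_\varepsilon\\
    z\ne q,\ t=q & \alpha_z(y) & q^{n-1}q & e'q^{k+1}w &
      \st{\bar q\,0^{n-1}U}{\dot{e'}\,\bar w\,0^{k+1}V}_\varepsilon\\
    z=q,\ k=0 & \alpha_y(w) & q^nq & e't &
      \st{\bar q\,0^nU}{\dot{e'}\,\bar t\,V}_\varepsilon\\
    z=q,\ k\ge1,\ t=q & \alpha_y(q) & q^nq & e'q^kw &
      \st{\bar q\,0^nU}{\dot{e'}\,\bar w\,0^kV}_\varepsilon\\
    z=q,\ k\ge1,\ t\ne q & \alpha_y(q) & q^{n+1}e' & t\,q^{k-1}w &
      \st{\overline{e'}\,0^{n+1}U}{\dot t\,\bar w\,0^{k-1}V}_\varepsilon\\
    \hline
  \end{array} \]
  The second line makes sense because $n\ge1$ when $z\ne q$. In every
  line $F_0'$ is a stub and $F_1'$ is a block. By the uniqueness in
  Lemma~\ref{factor}, this is the factorization of $b(x)$. The number of
  factors is unchanged, so the new state is the one in the last column.

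  The case is determined by the symbols $\bar z,\dot y,\bar w$ and by
  whether $\bar w$ is followed by $0$. In each case we rewrite these
  three symbols and move at most one $0$ from one stack to the other.
  This rule has radius $3$.
\end{proof}

For example, let $q=3$, $\sigma=1$ and $\alpha_1(2)=3$. Then $b$ sends
$331\cdot2331\cdot12$ to $33\cdot13331\cdot12$, where the dots mark the
factorization. On states this is the second line of the table:
\[ \st{\bar1\,0\,0\,\dot1\,\bar2\,P}{\dot2\,\bar1\,0\,0\,Q}\ \mapsto\
   \st{\bar3\,0\,\dot1\,\bar2\,P}{\dot1\,\bar1\,0\,0\,0\,Q}. \]

%****************************************************************
\part{Embeddings and Estimates}
\section{The Embedding Theorem}
\begin{theorem}\label{main}
  Let $G$ be a finitely generated group of bounded automorphisms of a
  regular rooted tree. Then $G$ embeds in $\Aut(\Lambda^\Z)$ for every
  finite alphabet $\Lambda$ with $|\Lambda|\ge2$, and $G$ embeds in $2V$.
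\end{theorem}

We use the following result of Ki Hang Kim and Fred
Roush~\cite{kim-roush}: the automorphism group of any full shift embeds
in the automorphism group of any mixing shift of finite type with more
than one point. It shows that the alphabet does not matter, and that the
theorem holds for all these shifts as well.

\begin{proof}
  By Theorem~\ref{bkn}, it is enough to embed $M_q^+$. We have seen that
  $\widehat g$ is local for $g\in A\cup B$. By Lemma~\ref{compose} it is
  local for all $g\in M_q$, and then by Lemma~\ref{first} it is local
  for all $g\in M_q^+$. So~\eqref{action} embeds $M_q^+$ in
  $\Mach(\Sigma)$.

  Proposition~\ref{toCA} now embeds $M_q^+$ in the automorphism group of
  the full shift on $4q+2$ symbols. The theorem of Kim and Roush gives
  all other alphabets.

  Proposition~\ref{to2V} gives a homomorphism $M_q^+\to2V$. Let $g\ne1$,
  and choose a word $x$ with $g(x)\ne x$. For every $N$, the triple
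  $\beta=(+,\bar q^{\,N},\bar q^{\,N})$ is a base. The state $[x,\beta]$
  is moved by $\widehat g$, and both its stacks have length at least $N$.
  Hence $g$ is not in the kernel.
\end{proof}

\begin{corollary}\label{examples}
  Each of the groups $\Aut(\{0,1\}^\Z)$ and $2V$ contains
  \begin{enumerate}
  \item every spinal group with a periodic defining sequence, and in
    particular the first Grigorchuk group;
  \item for every prime $p$, an infinite finitely generated $p$-group of
    intermediate growth;
  \item a finitely generated group whose growth is exponential but not
    uniformly exponential.
  \end{enumerate}
\end{corollary}
\begin{proof}
  Part (1) follows from Lemma~\ref{periodic} and the embeddings of
  $M_q^+$ just constructed. For (2), take $q=p$, $G_A=\Z/p\Z$ and
  $G_B=(\Z/p\Z)^2$. Let $\omega$ run cyclically through $p+1$
  epimorphisms with distinct kernels, and apply (1) and
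  Theorem~\ref{bs}. For (3), apply Theorem~\ref{main} to the group of
  non-uniform exponential growth in~\cite{bartholdi:wilson}, which is
  generated by finitely many bounded automorphisms of the $7$-regular
  rooted tree.
\end{proof}

The first Grigorchuk group lies in $M_8$, so our construction realizes it
directly on an alphabet of $34$ symbols.

Many different rates of growth occur. For a Grigorchuk $2$-group with
periodic $\omega$ and growth function $\gamma$, Anna Erschler and Tianyi
Zheng~\cite{ez} proved that $\log\log\gamma(n)/\log n$ has a limit, and
computed it. By~\cite{be}, the numbers so obtained are dense in
$[\alpha_0,1]$, where $\alpha_0\approx0.7674$ is the value for the first
Grigorchuk group. All these groups are groups of cellular automata.

%----------------------------------------------------------------
\section{Estimates on the Radius}
A product of $n$ cellular automata of bounded radius has radius $O(n)$.
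For the groups above much more is true. Let $|g|$ be the length of
$g\in M_q$ with respect to $A\cup B$.

\begin{theorem}[Radius Estimate]\label{radius}
  If $g\in M_q$ and $|g|\le n$, where $n\ge1$, then $\widehat g$ is local
  of radius $4\lceil\log_2n\rceil+8$. The corresponding cellular
  automaton on $4q+2$ symbols has radius $8\lceil\log_2n\rceil+16$.
\end{theorem}

The proof uses the simplest of the shortening estimates of~\cite{bs},
which holds in $M_q$ for the same reason as in spinal groups.

\begin{lemma}[Halving]\label{halving}
  For all $g\in M_q$ and $t\in Y$ we have $g_t\in M_q$ and
  $|g_t|\le(|g|+1)/2$.
\end{lemma}
\begin{proof}
  Since $A$ and $B$ are groups, a shortest word for $g$ alternates
  between them. It therefore has at most $(|g|+1)/2$ letters from $B$.
  The section $g_t$ is a product of one section of each letter. Sections
  of elements of $A$ are trivial, and sections of elements of $B$ lie in
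  $A\cup B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{radius}]
  Put $k=\lceil\log_2n\rceil$. By Lemma~\ref{halving}, for every word $u$
  of length $k$ we have $|g_u|-1\le(n-1)/2^k<1$. So $g_u\in A\cup B$, and
  $\widehat{g_u}$ is local of radius $8$. Applying Lemma~\ref{first} at
  each of the $k$ levels above gives radius $4k+8$. The last statement
  follows from Proposition~\ref{toCA}.
\end{proof}

It follows that in every finitely generated subgroup of $M_q^+$, the
elements of length $n$ have radius $O(\log n)$. For machines this order
of magnitude cannot be lowered.

\begin{proposition}
  For any embedding of a spinal group in any group $\Mach(\Sigma)$, there
  is $c>0$ with the following property. For all large $n$, some element
  of length at most $n$ is not local of any radius less than $c\log n$.
\end{proposition}
\begin{proof}
  A machine of radius $r\ge1$ is determined by its values on the
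  $r$-tops. There are at most $K^r$ of these, for a constant $K$
  depending on $\Sigma$, and each has at most $K^r$ possible images,
  since size is preserved. So there are at most $\exp(rK^r\log K)$
  machines of radius $r$. By Theorem~\ref{bs}, the ball of radius $n$
  has at least $\exp(c'\sqrt n)$ elements, for some $c'>0$. Comparing
  the two bounds gives the claim.
\end{proof}

%----------------------------------------------------------------
\section{Final Remarks and Open Questions}
Some condition on $\omega$ is needed in Corollary~\ref{examples}. There
are uncountably many isomorphism classes of spinal
groups~\cite{gri:degree}, while a countable group has only countably many
finitely generated subgroups. Periodicity enters our argument only in
Lemma~\ref{periodic}, where it makes the action of a generator
independent of the length of the initial run. It would be interesting to
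know whether $G_\omega$ embeds in $\Aut(\{0,1\}^\Z)$ for some sequence
$\omega$ that is not eventually periodic, for instance an automatic one.

The code gives access to the start of a word and to the end of its first
run, which is what bounded automorphisms need. An automorphism of
polynomial activity in the sense of~\cite{sidki} may have to skip several
runs, and we do not know whether two stacks are enough in that case. Nor
do we know whether every finitely generated contracting self-similar
group is a group of reversible cellular automata.

%----------------------------------------------------------------
\end{document}
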